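# A prime Banach space with a symmetric Rosenthal basis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a superreflexive Banach space $X$ with a symmetric basis that contains no copy of $c_0$ or of any $\ell_p$. Every normalized block basis in $X$ has a complemented subsequence equivalent to the basis, and every infinite-dimensional complemented subspace of $X$ is isomorphic to $X$. This answers in the negative Rosenthal's problem on characterizing $c_0$ and $\ell_p$, and Argyros's problem on unique spreading models. It also gives a prime space with an unconditional basis other than $c_0$ and $\ell_p$.

## 1. Introduction

### Known results

Zippin [Z] proved that a normalized basis equivalent to all its normalized block bases is equivalent to the unit vector basis of $c_0$ or some $\ell_p$. Much weaker forms of homogeneity occur in other spaces. Altshuler [A] constructed a space without $c_0$ or $\ell_p$ that has a unique symmetric basic sequence. Casazza, Dilworth, Kutzarova and Motakis [CDKM] found a space with a unique, non-symmetric, subsymmetric basic sequence. Dilworth, Kutzarova, Sarı and Stankov [DKSS] proved the same for duals of Tirilman spaces. Two well-known problems lie between these examples and Zippin's theorem.

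**Rosenthal's problem** [FPR]. Call a normalized basis a *Rosenthal basis* if every normalized block basis has a subsequence equivalent to it. Must it be equivalent to the unit vector basis of $c_0$ or $\ell_p$?

**Argyros's problem** [AOST]. If all spreading models of a Banach space are equivalent, must they be equivalent to the unit vector basis of $c_0$ or $\ell_p$?

Androulakis, Odell, Schlumprecht and Tomczak-Jaegermann [AOST] gave a positive answer to the second problem when the equivalences are uniform, or when $1$ is in the Krivine set. Ferenczi, Pelczar and Rosendal [FPR] did the same for the first problem. They also obtained a positive answer when the dual has a Rosenthal basis too, or when the subsequence can be selected continuously.

An infinite-dimensional space is *prime* if it is isomorphic to all its infinite-dimensional complemented subspaces. The spaces $c_0$ and $\ell_p$, $1\le p\le\infty$, are prime [P, L]. Gowers and Maurey [GM] constructed a prime space that is indecomposable, and so has no unconditional basis. Schlumprecht's space [S, AS] and its superreflexive relatives [CKKM] are complementably minimal: every infinite-dimensional subspace contains a complemented copy of the space. To our knowledge, however, the only spaces with an unconditional basis known to be prime were $c_0$ and $\ell_p$, $p<\infty$.

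### New results

**Theorem.** *There is a real Banach space $X$ with a normalized $1$-symmetric basis $(e_n)$ such that:*

1. *every seminormalized weakly null sequence in $X$ has a subsequence that is equivalent to $(e_n)$ and spans a complemented subspace;*
2. *$X$ is prime;*
3. *$X$ is $2$-concave and $r$-convex for every $r<2$, hence superreflexive, and it contains no copy of $c_0$ or of any $\ell_p$.*

**Corollary.** *Rosenthal's problem and Argyros's problem have negative answers. Moreover, $X$ is complementably minimal, and the compact operators form the only nontrivial closed ideal of operators on $X$.*

*Proof.* Normalized basic sequences in $X$ are weakly null, by reflexivity. So (1) and (3) give everything except the last assertion.

If $T$ is not compact, there is a normalized weakly null sequence $(z_n)$ with $\inf\|Tz_n\|>0$. Applying (1) twice gives operators $J,R$ with $Je_i=z_{n_i}$ and $RTz_{n_i}=e_i$. Thus $RTJ=I$. Finally, since $X$ has a basis, every nonzero closed ideal contains the compact operators. ∎

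The last property was known for $c_0$ and $\ell_p$ [GMF], and for the Argyros–Haydon space [AH], which has no unconditional basis.

### Method and tools

We build an auxiliary space $E$ from iterated $\ell_q$-sums along labelled trees, with a constraint on how sibling subtrees may overlap. Then $X$ is the pointwise product $E\cdot\ell_2$. The lower equivalence constants in (1) are not uniform, as [FPR] requires.

The construction is inspired by Schlumprecht's rapidly increasing sequences [S], by saturation under constraints [OS], and by the $\alpha$-index of [AM]. The passage from $E$ to $X$ is analogous to the interpolation in [CKKM]. The proof of (2) combines Pełczyński's decomposition method with a change of density in the style of [JJ, R] and the Eilenberg swindle.

The catalogue of primary spaces in [AK] includes reflexive spaces with a symmetric basis, citing Y.-H. Lin (1992). Primariness together with (1) would give another route to (2). We have not seen Lin's paper and do not use it.

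We use the following standard facts.

* **(F1)** A seminormalized weakly null sequence in a space with a basis has a subsequence whose terms are at distance tending to $0$ from those of a block basis [LT1, §1.a].
* **(F2)** In a space with a $1$-symmetric basis, the indicators of disjoint finite sets span a complemented subspace [LT1, §3.a].
* **(F3)** A $2$-concave lattice that is $r$-convex for some $r>1$ is superreflexive. The dual of a $2$-concave lattice is $2$-convex with the same constant [LT2, §§1.d, 1.f].
* **(F4)** (Krivine) Every operator $T$ on a Banach lattice satisfies $\|(\sum|Ty_i|^2)^{1/2}\|\le K_G\|T\|\,\|(\sum|y_i|^2)^{1/2}\|$ [LT2, 1.f.14].

Products, powers and inequalities of sequences are coordinatewise. We write $1_A$ both for the indicator of $A$ and for multiplication by it. Symmetric norms are applied to families indexed by any countable set. Throughout, $\mathcal U$ is a free ultrafilter on $\mathbb N=\{1,2,\dots\}$, and "for most $n$" means for all $n$ in some member of $\mathcal U$.

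## 2. The auxiliary space $E$

### Parameters

List all square matrices with nonnegative integer entries, each one infinitely often. Let $(a(v,j))_{v,j\in\mathbb N}$ be their block-diagonal sum. The diagonal blocks partition $\mathbb N$ into finite intervals, called *cells*. Let $\bar j$ be the largest element of the cell containing $j$.

Put $\eta_j=2^{2^{-j}}$ and $\pi_j=\prod_{i\ge j}\eta_i\le2$. Starting from $q_0=2$ and $\nu_0=0$, define recursively
$$g_j=2^{j+1}\prod_{i<j}G_i,\qquad G_j=g_j\bigl(1+\max_v a(v,j)\bigr).$$
Choose an integer $q_j>q_{j-1}$ so large that
$$\max\{2\bar j+2,\ 1+q_j\log_2G_j,\ \nu_{j-1}\}\le\eta_j^{q_j},\tag{2.1}$$
and set
$$N(j,v)=(g_ja(v,j))^{q_j},\qquad N_j=G_j^{q_j},\qquad \nu_j=\sum_vN(j,v).$$

### Width

For a finite nonempty $\Lambda\subset\mathbb N$ with maximum $m$, put $K(\Lambda)=\prod_{j\le\bar m}N_j$. Put $K(\emptyset)=1$. The function $K$ is monotone under inclusion.

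Consider finite families $(\Lambda_s)_s$ of finite subsets of $\mathbb N$. A family has *width $0$* if all its members are empty. It has *width at most $d+1$* if there are a family $(M_s)_s$ of width at most $d$ and finitely many pairwise disjoint finite intervals, each assigned to one index $s$, such that:

* **(W1)** $\Lambda_s$ is covered by $M_s$ and the intervals assigned to $s$;
* **(W2)** for all $s$ and $m$, at most $K(M_s\cap[1,m])$ of the intervals assigned to $s$ meet $[1,m]$.

Using no intervals shows that width at most $d$ implies width at most $d+1$. Using one interval at each step shows that a family of $k$ sets has width at most $k$. The *width* is the least possible bound.

For sets $\Lambda^n\subset\mathbb N$, let $\lim\Lambda^n$ be the set of points that lie in $\Lambda^n$ for most $n$.

**Lemma 1.**

(a) *Deleting indices or shrinking sets does not increase width.*

(b) *A point belongs to at most $d$ members of a family of width at most $d$.*

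(c) *If the families $(\Lambda_s^n)_{s\le k}$ have width at most $d$ for most $n$, then at most $d$ of the sets $\Lambda_s=\lim\Lambda_s^n$ are infinite.*

*Proof.* Parts (a) and (b) are immediate by induction on $d$.

Part (c) is trivial for $d=0$. For $d\ge1$, take families $(M_s^n)$ of width at most $d-1$ as in the definition, and put $M_s=\lim M_s^n$. By induction, at most $d-1$ of the $M_s$ are infinite. It suffices to rule out indices $s\ne t$ with $M_s,M_t$ finite and $\Lambda_s,\Lambda_t$ infinite.

Given such indices, put $r=K(M_s)$ and choose
$$u_0<v_1<u_1<\dots<v_r<u_r,\qquad u_i\in\Lambda_s\setminus M_s,\quad v_i\in\Lambda_t\setminus M_t.$$
For most $n$, the sets $\Lambda^n_s,\Lambda^n_t,M^n_s,M^n_t$ agree with their limits on $[1,u_r]$. Then each $u_i$ lies in an interval assigned to $s$, and each $v_i$ in one assigned to $t$. Since the intervals are disjoint, the $u_i$ lie in $r+1$ different intervals. This contradicts (W2). ∎

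### Trees

We define *trees* $T$ and seminorms $|\cdot|_T$ on $c_{00}$ recursively. Every node of a tree has a *type* $(j,v)$, where $j$ is its *label* and $v$ is its *tag*. Leaves are not counted as nodes. We write $\operatorname{supp}T$, $\operatorname{lab}T$ and $\operatorname{tag}T$ for the sets of leaves, labels and tags.

* Each $n\in\mathbb N$ is a tree, consisting of one leaf, and $|x|_n=|x(n)|$.
* Let $a(v,j)>0$. Let $T_1,\dots,T_k$, $k\ge1$, be trees with disjoint supports and all labels greater than $j$. Let $w$ be the width of $(\operatorname{tag}T_s)_{s\le k}$, and suppose that
$$k\le\lceil2^{-w}N(j,v)\rceil.\tag{2.2}$$
Then a root of type $(j,v)$ with children $T_1,\dots,T_k$ forms a tree $T$, and
$$|x|_T=\Bigl(\sum_{s\le k}|x|_{T_s}^{q_j}\Bigr)^{1/q_j}.$$

We call $w$ the width of the node. A *subtree* is a leaf, or a node together with all its descendants. The label and tag of a node lie in the same cell. By (2.2),
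$$k\le N(j,v)\le N_j,\qquad\text{and}\qquad w\le\log_2N_j\ \text{ if }k\ge2.\tag{2.3}$$
A root of type $(j,v)$ whose children are $N(j,v)$ leaves is a tree, which we call a *star*.

By Lemma 1(a), we again obtain a tree if we delete some but not all children of a node, or if we replace a subtree by one of its leaves. In particular, if $A$ meets $\operatorname{supp}T$, we may delete the leaves outside $A$ and the nodes left empty. The resulting *restriction* $T|A$ satisfies $|x|_{T|A}=|1_Ax|_T$.

Suppose all labels of $T$ are at least $j$, and $1\le q\le q_j$. Then $u\mapsto\bigl||u|^{1/q}\bigr|_T^q$ is a seminorm, since it is an iterated sum with exponents $q_i/q\ge1$. We refer to this as *$q$-convexity*. It implies
$$\Bigl|\sum x_i\Bigr|_T^{q_j}\le\sum|x_i|_T^{q_j}\ \text{ for disjointly supported }x_i,\qquad |x|_T\le\|x\|_{q_j}.\tag{2.4}$$

Define
$$\|x\|_{E,m}=\sup\{|x|_T:\operatorname{lab}T\subset[m,\infty)\},\qquad\|x\|_E=\|x\|_{E,1}.$$
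These are $1$-symmetric norms with $\|x\|_\infty\le\|x\|_{E,m}\le\|x\|_{q_m}$, and they decrease with $m$. Induction on $T$, using (2.3), gives
$$|x|_T\le\Bigl(\prod_{j\in\operatorname{lab}T,\ j<m}G_j\Bigr)\|x\|_{E,m}.\tag{2.5}$$
In particular, all these norms are equivalent.

## 3. Estimates in $E$

All vectors in this section belong to $c_{00}$.

**Lemma 2 (upper estimate).** *If $x_1,\dots,x_r$ are disjointly supported and $T$ is a tree, then $|\sum x_i|_T\le\|(|x_i|_T)_i\|_E$. Hence $\|\sum x_i\|_E\le\|(\|x_i\|_E)_i\|_E$.*

*Proof.* We claim that if $u,y$ are disjointly supported and $\operatorname{supp}y$ meets $\operatorname{supp}T$, then
$$|u+y|_T\le\bigl|u+|y|_Te_n\bigr|_T\quad\text{for some }n\in\operatorname{supp}y\cap\operatorname{supp}T.$$
This is clear for a leaf. Otherwise let the root have label $j$ and children $T_s$, and put $q=q_j$. Let $S$ be the set of $s$ for which $\operatorname{supp}T_s$ meets $\operatorname{supp}y$. For $s\in S$ choose $n_s$ by induction. By $q$-convexity, the function
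$$\Phi(t)=\sum_{s\in S}|u+t_s^{1/q}e_{n_s}|_{T_s}^q+\sum_{s\notin S}|u|_{T_s}^q$$
is convex on the simplex $\{t_s\ge0,\ \sum t_s=|y|_T^q\}$. At the point $t_s=|y|_{T_s}^q$ its value is at least $|u+y|_T^q$. It attains its maximum at a vertex, which proves the claim.

Discard the $x_i$ that vanish on $\operatorname{supp}T$, and apply the claim to each remaining one in turn. We get $|\sum x_i|_T\le\bigl|\sum|x_i|_Te_{n_i}\bigr|_T$ with distinct $n_i$. Now use symmetry. ∎

**Lemma 3 (grafting).** *Let $I\subset\mathbb N$ be finite, and let $(S_i)_{i\in I}$ be trees with disjoint supports. Suppose that $\operatorname{tag}S_i\subset J_i$, where the $J_i$ are disjoint finite intervals with $\min J_i\ge i$. Then*
$$\Bigl\|\sum_{i\in I}|x|_{S_i}e_i\Bigr\|_E\le2\|x\|_E.$$

*Proof.* Put $c=\sum_{i\in I}|x|_{S_i}e_i$. Call a tree *prepared* if each of its nodes, say of type $(j,v)$ and width $w$, has at most $\lceil2^{-w-1}N(j,v)\rceil$ children and has only leaves greater than $\bar j$ below it.

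*Step 1.* If $T$ has all labels at least $j$, there is a prepared tree $T'$ with $|c|_T\le\pi_j|c|_{T'}$ whose leaves, labels and tags are among those of $T$.

We use induction on height. A leaf is prepared. Otherwise we may assume that the root has type $(j,v)$. By (2.4), $|c|_T^{q_j}$ is bounded by the sum of at most $\bar j+1$ terms $|c|_S^{q_j}$, where $S$ is either a leaf $i\le\bar j$ of $T$ or the restriction $T|(\bar j,\infty)$. If a leaf gives the largest term, let $T'$ be that leaf.

Otherwise let the root of the restriction have $k$ children. Keep the $\lceil k/2\rceil$ children on which $c$ has the largest seminorms, and replace each by the prepared tree given by induction. The result is prepared, by Lemma 1(a) and the identity $\lceil\lceil t\rceil/2\rceil=\lceil t/2\rceil$. In either case we lose at most a factor $(2\bar j+2)^{1/q_j}\pi_{j+1}\le\pi_j$.

*Step 2.* By Step 1 and restriction, it suffices to show that $|c|_T\le\|x\|_E$ for every prepared $T$ with support in $I$. Replace each leaf $i$ of $T$ by $S_i$, and call the result $T^*$. Then $|x|_{T^*}=|c|_T$, so we need only check that $T^*$ is a tree.

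The ancestors of the leaf $i$ have labels and tags in cells lying entirely below $i$. The tags of $S_i$ are at least $i$, so its labels lie in later cells. Thus labels increase along the branches of $T^*$.

Condition (2.2) is unchanged inside each $S_i$. Consider a node of $T$ with children $T_s$. Put $M_s=\operatorname{tag}T_s$, and assign $J_i$ to $s$ when $i\in\operatorname{supp}T_s$. Then (W1) holds for the new tag sets.

To check (W2), suppose that $i\in\operatorname{supp}T_s$ and that $J_i$ meets $[1,m]$. Then $i\le m$, so all ancestors of $i$ in $T_s$ have tags in $M_s\cap[1,m]$. Labels increase strictly along branches, and a node with label $j$ has at most $N_j$ children. Hence there are at most $K(M_s\cap[1,m])$ such leaves.

The width of the node therefore increases by at most one. Since $T$ was prepared, (2.2) holds in $T^*$. ∎

**Lemma 4 (lower estimate).** *Let $F_1,F_2,\dots$ be disjoint finite sets. Let $m_1<m_2<\cdots$ be left endpoints of cells with $|F_i|\le q_{m_{i+1}}$. Then*
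$$\bigl\|(\|1_{F_i}x\|_{E,m_i})_i\bigr\|_E\le4\|x\|_E.$$

*Proof.* For each $i$ with $1_{F_i}x\ne0$, choose a tree supported in $F_i$, with labels at least $m_i$, on which $x$ has seminorm at least $\frac34\|1_{F_i}x\|_{E,m_i}$. Replace each maximal subtree with all labels at least $m_{i+1}$ by a leaf of that subtree at which $|x|$ is largest. By (2.4), this loses at most a factor $|F_i|^{1/q_{m_{i+1}}}\le3/2$.

The resulting tree $S_i$ has its labels in $J_i=[m_i,m_{i+1})$. This interval is a union of cells, so it also contains the tags. Apply Lemma 3. ∎

**Lemma 5 (non-vanishing).** *Let $(x_n)$ be bounded in $\|\cdot\|_E$, and put $\beta_m=\lim_{\mathcal U}\|x_n\|_{E,m}$. If $\beta_m\to0$, then $\beta_1=0$.*

*Proof.* It suffices to prove that $\beta_j\le\eta_j\beta_{j+1}$ for all $j$, since then $\beta_1\le2\beta_m$ for all $m$.

Choose trees $T_n$ with labels at least $j$ and $\lim_{\mathcal U}|x_n|_{T_n}=\beta_j$. We may assume that for most $n$ the root has label $j$ and children $T_{n,1},\dots,T_{n,k}$, with a fixed $k\ge2$. In all other cases $\beta_j\le\beta_{j+1}$.

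By (2.3) and Lemma 1(c), the set $\lim\operatorname{tag}T_{n,s}$ is infinite for at most $\log_2N_j$ indices $s$. For these indices we use $\lim_{\mathcal U}|x_n|_{T_{n,s}}\le\beta_{j+1}$.

For any other $s$, the set $L=\lim\operatorname{lab}T_{n,s}$ is finite, because the label and tag of a node share a finite cell. By (2.5),
$$\lim_{\mathcal U}|x_n|_{T_{n,s}}\le\Bigl(\prod_{i\in L}G_i\Bigr)\beta_m\quad\text{for every }m,$$
so this limit is $0$. Hence $\beta_j\le(\log_2N_j)^{1/q_j}\beta_{j+1}\le\eta_j\beta_{j+1}$. ∎

The last estimate shows that $E$ encodes the matrix $a$. Fix disjoint sets $A_j\subset\mathbb N$ with $|A_j|=\nu_j$. For $c\ge0$ put $\hat c(v)=\max_ja(v,j)c_j$.

**Lemma 6.** *If $c\ge0$ and $x=\sum_jc_jg_j^{-1}1_{A_j}$, then $\frac12\|\hat c\|_E\le\|x\|_E\le5\|\hat c\|_E$.*

*Proof.* Partition $A_j$ into sets $A_{j,v}$ of size $N(j,v)$. For each $v$ with $\hat c(v)>0$, choose $j$ attaining the maximum, and let $S_v$ be the star of type $(j,v)$ on $A_{j,v}$. Then $|x|_{S_v}=\hat c(v)$. Lemma 3 with $J_v=\{v\}$ gives the lower bound.

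For the upper bound, fix a tree $T$. The *home* of a leaf in $A_j$ is its ancestor with label $j$, if there is one.

The restriction of $T$ to the leaves in $A_j$ that have no home does not use the label $j$. By (2.5), (2.4) and (2.1), the part of $x$ on these leaves has seminorm at most
$$\Bigl(\prod_{i<j}G_i\Bigr)\nu_j^{1/q_{j+1}}\frac{c_j}{g_j}\le2^{-j}c_j.$$
If $A_j\ne\emptyset$, then $c_j\le\|\hat c\|_\infty$. So all leaves without a home together contribute at most $\|\hat c\|_E$.

Let $x_v$ be the part of $x$ on the leaves whose home has tag $v$. By Lemma 2, it remains to show that $|x_v|_T\le4\hat c(v)$.

Fix $v$. For a subtree $S$, let $y_S$ be the part of $x_v$ on the leaves whose home is a node of $S$. We show by induction that
$$|y_S|_S\le2\pi_j\hat c(v)\quad\text{if all labels of $S$ are at least }j.$$
For a leaf, $y_S=0$. Otherwise let the root have label $j$ and children $S_s$. Then $y_S=y+\sum_sy_{S_s}$, where $y$ is the part whose home is the root. If $y\ne0$, the root has type $(j,v)$ and $y$ is supported in $A_j$. Therefore
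$$|y|_S\le N(j,v)^{1/q_j}\nu_j^{1/q_{j+1}}c_j/g_j\le2\hat c(v).$$
If $y_{S_s}\ne0$, then $v\in\operatorname{tag}S_s$. By Lemma 1(b) and (2.3), this happens for at most $\log_2N_j$ indices $s$. So (2.4) and (2.1) give
$$|y_S|_S\le(1+\log_2N_j)^{1/q_j}\,2\pi_{j+1}\hat c(v)\le2\pi_j\hat c(v).\qquad∎$$

## 4. The space $X$: proof of (1) and (3)

For $z\in c_{00}$ define
$$\|z\|_{X,m}=\inf\{\|x\|_{E,m}\|u\|_2:\ 0\le x,u\in c_{00},\ |z|\le xu\},\qquad\|z\|_X=\|z\|_{X,1}.$$
These functionals are $1$-symmetric, mutually equivalent and decreasing in $m$. They satisfy $\|z\|_{X,m}\ge\|z\|_2$ and $\|e_n\|_{X,m}=1$.

Let $2\le q\le q_m$ and $1/r=1/q+1/2$. Given $0\ne|z_i|\le x_iu_i$, rescale the factors so that $\|x_i\|_{E,m}^q=\|u_i\|_2^2$. By Hölder's inequality,
$$\Bigl(\sum|z_i|^r\Bigr)^{1/r}\le\Bigl(\sum x_i^q\Bigr)^{1/q}\Bigl(\sum u_i^2\Bigr)^{1/2}.$$
Together with $q$-convexity, this shows that $\|\cdot\|_{X,m}$ is $r$-convex with constant $1$. The case $q=2$ is the triangle inequality. Let $X$ be the completion of $(c_{00},\|\cdot\|_X)$. Since $q_m\to\infty$, it is $r$-convex for every $r<2$.

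If $z=(\sum z_i^2)^{1/2}\le xu$, then $|z_i|\le xu_i$, where $u_i=u|z_i|/z$ and $0/0=0$. Since $\sum\|u_i\|_2^2\le\|u\|_2^2$, the space $X$ is $2$-concave with constant $1$. By (F3) it is superreflexive.

**Proposition 7.** *For every normalized block basis $(z_n)$ in $X$ there are a subsequence $(z_{n_i})$ and bounded operators $J,R$ on $X$ with $Je_i=z_{n_i}$ and $Rz_{n_i}=e_i$.*

*Proof.* *The operator $J$.* Write $|z_n|\le x_nu_n$, with both factors supported in $\operatorname{supp}z_n$, and with $\|x_n\|_E\le2$ and $\|u_n\|_2\le1$. If $|d|\le ch$ with $c,h\ge0$, then
$$\Bigl|\sum d_nz_n\Bigr|\le\Bigl(\sum c_nx_n\Bigr)\Bigl(\sum h_nu_n\Bigr).$$
Lemma 2 gives $\|\sum d_nz_n\|_X\le2\|d\|_X$. So $J$ is bounded for every choice of subsequence.

*The number $\alpha=\inf_m\lim_{\mathcal U}\|z_n\|_{X,m}$ is positive.* Suppose not. Choose $p_1<p_2<\cdots$ with $\lim_{\mathcal U}\|z_n\|_{X,p_k}<4^{-k}$, and put
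$$D_n=\{k\le n:\|z_n\|_{X,p_k}<4^{-k}\}.$$
Each $k$ lies in $D_n$ for most $n$. For $k\in D_n$, write $|z_n|\le x_{n,k}u_{n,k}$ with $\|x_{n,k}\|_{E,p_k}\le2^{-k}$ and $\|u_{n,k}\|_2\le2^{-k}$. When $1\in D_n$, set
$$x'_n=\min_{k\in D_n}x_{n,k},\qquad u'_n=\max_{k\in D_n}u_{n,k}.$$
Then $|z_n|\le x'_nu'_n$ and $\|u'_n\|_2\le1$, so $\|x'_n\|_E\ge1$. For the other $n$ put $x_n'=0$. The sequence $(x'_n)$ is bounded by (2.5), and $\lim_{\mathcal U}\|x'_n\|_{E,p_k}\le2^{-k}$ for all $k$. This contradicts Lemma 5.

*The operator $R$.* Choose alternately left endpoints of cells $m_1<m_2<\cdots$ and indices $n_1<n_2<\cdots$ such that, with $F_i=\operatorname{supp}z_{n_i}$,
$$\|z_{n_i}\|_{X,m_i}>\alpha/2,\qquad|F_i|\le q_{m_{i+1}}.$$
If $|z|\le xu$, then $\|1_{F_i}z\|_{X,m_i}\le\|1_{F_i}x\|_{E,m_i}\|1_{F_i}u\|_2$. So Lemma 4 gives
$$\bigl\|(\|1_{F_i}z\|_{X,m_i})_i\bigr\|_X\le4\|z\|_X.$$
By Hahn–Banach there are functionals $f_i$ with $f_i(z_{n_i})=1$ and $|f_i(z)|\le(2/\alpha)\|1_{F_i}z\|_{X,m_i}$. Then $Rz=\sum f_i(z)e_i$ has norm at most $8/\alpha$, and $Rz_{n_i}=e_i$. ∎

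*Proof of (1).* By (F1) and Proposition 7, we may assume that our sequence $(y_i)$ satisfies $\|y_i-Je_i\|\to0$, where $RJ=I$. By symmetry, passing to a further subsequence does not increase the norms of $J$ and $R$. So we may assume that $\sum\|y_i-Je_i\|<1/\|R\|$. Then $J'e_i=y_i$ defines a bounded operator, and $RJ'$ is invertible. Thus $J'$ is an isomorphism onto a complemented subspace. ∎

**Lemma 8.** *Let $B_j$ be disjoint nonempty finite sets, and let $d\in c_{00}$. Put*
$$\rho=\inf\Bigl\{\Bigl\|\sum c_j1_{B_j}\Bigr\|_E\|h\|_2:\ 0\le c,h\in c_{00},\ |d|\le ch\Bigr\}.$$
*Then $z=\sum d_j|B_j|^{-1/2}1_{B_j}$ satisfies $\rho/3\le\|z\|_X\le\rho$.*

*Proof.* The upper bound is immediate. Suppose that $|z|\le xu$. Put $h_j=\|1_{B_j}u\|_2$ and $c_j=|d_j|/h_j$, with $0/0=0$. On at least half of $B_j$ we have $u\le\sqrt2h_j|B_j|^{-1/2}$, and hence $c_j\le\sqrt2x$. By symmetry and the triangle inequality, $\|\sum c_j1_{B_j}\|_E\le2\sqrt2\|x\|_E$. Also $\|h\|_2\le\|u\|_2$. ∎

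*End of the proof of (3).* By Lemma 8, $n^{-1/2}\|1_{[1,n]}\|_X$ is comparable to $\|1_{[1,n]}\|_E$. Stars show that this quantity is unbounded. By (2.4) and (2.5), it is $O(n^\varepsilon)$ for every $\varepsilon>0$. So $(e_n)$ is not equivalent to the unit vector basis of any $\ell_p$. By (1), $X$ contains no $\ell_p$ with $1<p<\infty$. Reflexivity excludes $c_0$ and $\ell_1$. ∎

## 5. A supply of complemented subspaces

**Proposition 9.** *Let $\Gamma$ and $V$ be countable sets. Let $\lambda_v:\Gamma\to[0,\infty)$, $v\in V$, be finitely supported functions such that each point of $\Gamma$ lies in at least one and at most three of their supports. Then the completion of $c_{00}(\Gamma)$ under*
$$\|z\|=\bigl\|(\|\lambda_vz\|_2)_{v\in V}\bigr\|_X$$
*is isomorphic to a complemented subspace of $X$.*

*Proof.* *Reduction to the matrix $a$.* Choose finite sets $C_1\subset C_2\subset\cdots$ with union $\Gamma$ such that $C_{n+1}$ contains every support that meets $C_n$. Put $C_0=\emptyset$ and $\Gamma_n=C_n\setminus C_{n-1}$. Each support lies in the union of two consecutive sets $\Gamma_n$.

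Our space is the direct sum of its restrictions to $\bigcup_{n\text{ odd}}\Gamma_n$ and $\bigcup_{n\text{ even}}\Gamma_n$. Since $X\cong X\oplus X$, we may treat these separately. So we may assume that the matrix $(\lambda_v(\gamma))$ is a direct sum of finite matrices.

Multiply each finite matrix by a scalar so that its nonzero entries are at least $1$. This is a diagonal change of variables. Round the entries down to integers, which changes the norm by at most a factor $2$. After padding with zeros, these matrices occur as distinct diagonal blocks of $a$. By the symmetry of $X$, we may therefore assume that $\Gamma$ is a set of columns of $a$, each with one, two or three nonzero entries, and that the norm is
$$\|d\|_a=\|\tilde d\|_X,\qquad\tilde d(v)=\Bigl(\sum_{j\in\Gamma}a(v,j)^2d_j^2\Bigr)^{1/2}.$$

*The embedding.* By (F2), the vectors $w_j=g_j^{-1}\nu_j^{-1/2}1_{A_j}$, $j\in\Gamma$, span a complemented subspace of $X$. By Lemmas 6 and 8, $\|\sum d_jw_j\|_X$ is equivalent to
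$$\sigma(d)=\inf\{\|\hat c\|_E\|h\|_2:\ 0\le c,h\in c_{00}(\Gamma),\ |d|\le ch\}.$$
We show that $\sigma(d)\le\|d\|_a\le\sqrt3\,\sigma(d)$.

If $|d|\le ch$, then $\tilde d(v)\le\hat c(v)\bigl(\sum_{j:\,a(v,j)>0}h_j^2\bigr)^{1/2}$. The second factor has $\ell_2$-norm at most $\sqrt3\|h\|_2$. This gives the second inequality.

Conversely, suppose that $\tilde d\le xu$ with $x,u\ge0$. For $d_j\ne0$ put
$$c_j=\min\{x(v)/a(v,j):a(v,j)>0\}>0,\qquad h_j=|d_j|/c_j.$$
For the other $j$ put $c_j=h_j=0$. Then $|d|=ch$ and $\hat c\le x$, and
$$\sum_jh_j^2\le\sum_{v:\,x(v)>0}\frac{\tilde d(v)^2}{x(v)^2}\le\|u\|_2^2.$$
This gives the first inequality. ∎

## 6. The space $X$ is prime

We first put an arbitrary projection into a convenient form. By reflexivity, $c_{00}$ is dense in $X^*$ as well as in $X$.

**Lemma 10.** *Every projection on $X$ is similar to a projection whose matrix has finitely many nonzero entries in each row and each column.*

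*Proof.* Let $P$ be a projection. Let $M\subset c_{00}\subset X$ and $M'\subset c_{00}\subset X^*$ be finite-dimensional subspaces, invariant under $P$ and $P^*$ respectively. Fix $n$.

If $Pe_n\in c_{00}$, put $U=I$. Otherwise choose $f\in X^*$ that vanishes on $M$ and at $e_n$, with $f(Pe_n)=1$, and put
$$Uz=z-f(z)1_{(N,\infty)}Pe_n.$$
For large $N$, the operator $U$ is as close to $I$ as we wish, $U$ fixes $M$ and $e_n$ pointwise, and $U^*$ fixes $M'$ pointwise.

In both cases $P'=UPU^{-1}$ agrees with $P$ on $M$, its adjoint agrees with $P^*$ on $M'$, and $P'e_n\in c_{00}$. The subspace $M+\operatorname{span}\{e_n,P'e_n\}\subset c_{00}$ is $P'$-invariant, and we take it as the new $M$. By reflexivity, the same step applies to $P^*$ and $e_n^*$.

Start with $M=M'=\{0\}$, and alternate the two steps for $n=1,2,\dots$. Take the operators $U$ so close to $I$ that their products converge to an invertible operator. The limiting projection has the required form. ∎

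The next lemma is a version of a known change of density [JJ, R]. We include the proof.

**Lemma 11.** *Let $P$ be an operator on $X$ such that $P$ and $P^*$ preserve $c_{00}$. Then there are $\omega_i>0$ such that $P$ is bounded on $c_{00}$ for the norm $\|z\|_H=(\sum\omega_i^2z(i)^2)^{1/2}$.*

*Proof.* By (F3), $\rho(u)=\||u|^{1/2}\|_{X^*}^2$ is a lattice norm on $c_{00}$. Call a nonnegative sequence a *density* if it defines a functional of norm at most $1$ on $(c_{00},\rho)$. Fix $\kappa>K_G\|P\|$.

Given a density $f$, consider the finite sums $\sum y_i^2$ with $y_i\in c_{00}$ and $\sum\langle f,(P^*y_i)^2\rangle\ge\kappa^2$. They form a convex set, on which $\rho\ge1$ by (F4). Hence some functional of norm at most $1$ is at least $1$ on this set. Its absolute value is a density $f'$, and by homogeneity
$$\langle f,(P^*y)^2\rangle\le\kappa^2\langle f',y^2\rangle\qquad(y\in c_{00}).$$

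Put $f_0(i)=2^{-i}$, $f_{n+1}=f_n'$ and $F=\sum_{n\ge0}2^{-n}f_n$. Then $\langle F,(P^*y)^2\rangle\le2\kappa^2\langle F,y^2\rangle$. By duality, $\omega_i=F(i)^{-1/2}$ works. ∎

**Proposition 12.** *If $Y$ is a complemented subspace of $X$, then $X\cong X\oplus Y$.*

*Proof.* We may assume that $Y=PX$, with $P$ as in Lemma 10. Take $H$ from Lemma 11. Partition $\mathbb N$ into finite intervals $I_1<I_2<\cdots$ such that the matrix entry $P(i,i')$ vanishes unless $i$ and $i'$ lie in the same or in adjacent intervals. For $c\ge0$ put
$$W_c=\bigcup_{n=100c+1}^{100c+100}I_n,\qquad W'_c=\bigcup_{n=100c-49}^{100c+50}I_n,$$
where $I_n=\emptyset$ for $n\le0$. These are two partitions of $\mathbb N$. The operator $D=\sum_c1_{W_c}P1_{W_c}$ is bounded for both $X$ and $H$, by averaging over signs.

We will introduce two extra indices. The first, $k$, is used to conjugate an enlargement of $P$ into block-diagonal form. The second, $l$, indexes infinitely many copies of the resulting projection.

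*Step 1: a space $Z$.* Since $W_c$ is finite, we can choose $s_c>0$ such that $s_c\|1_{W_c}y\|_H\le2^{-c-1}\|y\|_X$ for all $y$. Put $t_0=s_0$ and $t_c=\min(s_{c-1},s_c)$ for $c\ge1$. For a finitely supported array $z=(z_{k,l})_{k,l\ge0}$ of vectors in $c_{00}$, define
$$
\begin{aligned}
A(z)&=\Bigl\|\Bigl(\sum_{k,l}4^{-k-l}z_{k,l}^2\Bigr)^{1/2}\Bigr\|_X,\\
B(z)&=\Bigl\|\Bigl(s_c\Bigl(\sum_l4^{-l}\|1_{W_c}z_{k,l}\|_H^2\Bigr)^{1/2}\Bigr)_{c,k}\Bigr\|_X,\\
C(z)&=\Bigl\|\bigl(t_c\|1_{W'_c}z_{k,l}\|_H\bigr)_{c,k,l}\Bigr\|_X.
\end{aligned}
$$
Let $Z$ be the completion under $A+B+C$. The choice of $s_c$ and $t_c$ gives
$$B(z)\le A(z)\ \text{ if $z$ is supported on }k=0,\qquad C(z)\le2B(z)\ \text{ if $z$ is supported on }l=0.\tag{6.1}$$

Each of $A,B,C$ has the form $\|(\|\lambda_vz\|_2)_v\|_X$, where the supports of the $\lambda_v$ partition the set of triples $(i,k,l)$. For $C$ these supports are finite. For $A$ and $B$, each $\lambda_v$ is square-summable and involves only finitely many values of $i$. Moreover,
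$$|z_{k,l}(i)|\le C(z)/(t_c\omega_i)\qquad(i\in W'_c).$$
So each $\lambda_v$ belonging to $A$ or $B$ has a finitely supported truncation $\lambda_v'$ with $\|(\lambda_v-\lambda_v')z\|_2\le\varepsilon_vC(z)$ for all $z$, where $\sum\varepsilon_v\le1$. After truncation, the three families together define an equivalent norm on $Z$ of the kind in Proposition 9. Hence $Z$ is isomorphic to a complemented subspace of $X$.

*Step 2: operators on $Z$.* A *band matrix* will mean a matrix $(T_{k,k'})_{k,k'\ge0}$ of linear maps on $c_{00}$ that has finitely many distinct entries and satisfies $T_{k,k'}=0$ when $|k-k'|$ is large. It acts by $(Tz)_{k,l}=\sum_{k'}T_{k,k'}z_{k',l}$. Products of band matrices are band matrices.

A band matrix is a finite sum of products of three operators: a coordinate projection in $k$, a shift in $k$, and a single entry applied to every $z_{k,l}$. The first two are bounded for each of $A,B,C$. So a band matrix is bounded

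* for $A$, if its entries are bounded on $X$, by (F4);
* for $B$, if its entries are bounded for $H$ and commute with every $1_{W_c}$;
* for $C$, if its entries are bounded for $H$ and commute with every $1_{W'_c}$.

*Step 3: a projection on $Z$.* For a linear map $b$ on $c_{00}$, put
$$\Theta(b)=\begin{pmatrix}I&b\\0&I\end{pmatrix}\begin{pmatrix}I&0\\-b&I\end{pmatrix}\begin{pmatrix}I&b\\0&I\end{pmatrix}.$$
Its inverse is $\Theta(-b)$. If $b^2=b$, then $\Theta(b)=\begin{pmatrix}I-b&b\\-b&I-b\end{pmatrix}$, and direct multiplication gives
$$
\begin{aligned}
\Theta(b)\operatorname{diag}(0,I)\Theta(-b)&=\operatorname{diag}(b,I-b),\\
\Theta(b)\operatorname{diag}(I-b,b)\Theta(-b)&=\operatorname{diag}(I,0).
\end{aligned}\tag{6.2}
$$
Define the band matrices
$$U(b)=I\oplus\Theta(b)\oplus\Theta(b)\oplus\cdots,\qquad V(b)=\Theta(b)\oplus\Theta(b)\oplus\cdots,$$
$$Q_0=\operatorname{diag}(P,0,I,0,I,\dots),\qquad Q_1=\operatorname{diag}(0,0,I,0,I,\dots),$$
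$$Q(b)=V(b)U(b)Q_0U(-b)V(-b).$$
Each $Q(b)$ is idempotent. By (6.2), conjugation by $U(I-P)$ turns $Q_0$ into $\operatorname{diag}(P,I-P,P,I-P,\dots)$, and therefore
$$Q(I-P)=\operatorname{diag}(I,0,I,0,\dots).\tag{6.3}$$

We claim that $Q=Q(I-D)$ is bounded on $Z$. By Step 2, $U(\pm(I-D))$, $V(\pm(I-D))$ and $Q_1$ are bounded for $A+B$. So is $Q_0-Q_1$, since it is bounded for $A$ and (6.1) applies to its range. Hence $Q$ is bounded for $A+B$.

The entries of $Q$ are polynomials of degree at most $13$ in $D$ and $P$, so they are bounded for $H$. It remains to show that they commute with every $1_{W'_c}$.

Let $i$ and $i'$ lie in different sets $W'_c$. The $(i,i')$ matrix coefficient of a word of length at most $13$ in $D$ and $P$ is a sum over paths from $i$ to $i'$ with at most $13$ steps. Each step stays in one interval $I_n$ or moves to an adjacent one. Such a path passes between $I_{100c+50}$ and $I_{100c+51}$ for some $c$, so it stays inside $W_c$. There $D$ and $P$ have the same matrix coefficients.

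Thus the $(i,i')$ coefficient of an entry of $Q$ is unchanged when $D$ is replaced by $P$. By (6.3) it is zero. So $Q$ is bounded for $C$, which proves the claim.

*Step 4: absorption.* Let $Z_0\subset Z$ be the subspace supported on $l=0$. The shift $l\mapsto l+1$ multiplies $A$ and $B$ by $1/2$ and preserves $C$. So it is an isomorphism of $Z$ onto the subspace supported on $l\ge1$. The projection $Q$ commutes with this shift and with the coordinate projection onto $Z_0$. Consequently
$$QZ\cong QZ_0\oplus QZ.$$
By Step 1, $QZ$ is isomorphic to a complemented subspace of $X$. It follows that $X\cong X\oplus QZ_0$. The same argument for $Q_1$ gives $X\cong X\oplus Q_1Z_0$.

By (6.1), the norm of $Z_0$ is equivalent to $A+B$. So $V(I-D)U(I-D)$ is an automorphism of $Z_0$, and $QZ_0\cong Q_0Z_0$. Again by (6.1), the norm on the subspace $k=l=0$ is equivalent to that of $X$. Hence $Q_0Z_0\cong Y\oplus Q_1Z_0$. Altogether,
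$$X\cong X\oplus QZ_0\cong X\oplus Q_1Z_0\oplus Y\cong X\oplus Y.\qquad∎$$

*Proof of (2).* Let $Y\subset X$ be complemented and infinite-dimensional. It contains a normalized weakly null sequence, so (1) gives $Y\cong X\oplus Y'$ for some $Y'$. Since $X\cong X\oplus X$, Proposition 12 yields
$$Y\cong X\oplus X\oplus Y'\cong X\oplus Y\cong X.$$
This completes the proof of the Theorem. ∎
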